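\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\GG}{\mathbb G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\tw}{\tilde\omega}
\newcommand{\ttau}{\tilde\tau}

\title{Limiting geodesics for first-passage percolation on $\Z^2$\\ with arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Auffinger, Damron and Hanson asked whether the geodesics from a fixed point of
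$\Z^2$ to $(n,0)$ converge, and conjectured that Busemann limits exist in every
direction. We prove both statements for every nonconstant i.i.d.\ weight
distribution. Atoms are allowed, no moment is assumed, and weights may be
infinite as long as the finite ones percolate. In fact the differences
$\tau(x,z)-\tau(y,z)$ are almost surely \emph{constant} for all distant $z$ in
a small sector about the given direction. Hence the graph of all geodesics to
$z$ converges even when there are ties, as for Bernoulli weights or for the
graph distance in supercritical percolation. As part of the proof we show, in
the same generality, that the limit shape has no corners.
\end{abstract}

\section{Introduction}

First-passage percolation, which goes back to Hammersley and Welsh \cite{HW},
makes $\Z^2$ into a random metric space by giving each edge an independent
passage time. A basic question about this space is whether a distant target
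has a well-defined effect on a bounded region. When $z$ tends to infinity in a
fixed direction, do the geodesics from the origin to $z$ settle down? Do the
differences $\tau(x,z)-\tau(y,z)$ of passage times converge?

Newman \cite{N} and Licea--Newman \cite{LN} answered these questions in almost
every direction for continuous weights, assuming that the limit shape is
uniformly curved. After the work of Hoffman \cite{H}, the curvature hypothesis
was weakened to differentiability by Damron--Hanson \cite{DH14,DH17} and
Ahlberg--Hoffman \cite{AH}, who assume unique passage times and a moment
condition. Auffinger, Damron and Hanson \cite{ADH} took a different route. On
subsets of $\Z^2$ that have a boundary, they obtained limits along the boundary
for essentially arbitrary weights. They left open the convergence of geodesics
to $(n,0)$ in the full plane, and conjectured \cite[Remark 1.2]{ADH} that
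Busemann limits exist there along every sequence with an asymptotic direction.

There has been recent progress on the limit shape. OpenAI \cite{OAI} proved
differentiability for Gamma weights, which settles the question for these laws
when combined with the results above. Janjigian, Rassoul-Agha and
Sepp\"al\"ainen \cite{JRS} adapted that proof to directed last-passage
percolation with general weights under moment conditions, and expect the same
extension for first-passage percolation. An unrefereed draft described in
\cite{S} asserts uniform curvature for laws with an exponential moment and a
subcritical atom at the minimum. We use none of these results. Differentiability
at the edge of the percolation cone is due to Auffinger--Damron \cite{AD}.

In this paper we prove the conjecture of \cite{ADH} for every i.i.d.\ law other
than a point mass. The theorem applies to laws with flat edges, to heavy tails
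and to the graph distance on a percolation cluster. Its conclusion is also
stronger than convergence, and this matters when there are atoms. An edge lies
on a geodesic when a certain equality holds, so convergence of the differences
$\tau(x,z)-\tau(y,z)$ does not by itself give convergence of geodesics. We show
that the differences are eventually constant.

The proof has three steps. First we rule out corners of the limit shape. Like
the arguments of \cite{OAI,JRS}, ours studies crossings of thin tubes and ends
with the van den Berg--Kesten inequality, in the tradition of \cite{K,A}. In
place of their change of measure we use the stationary Busemann functions of
\cite{H,DH14}. The randomness of the weights is then needed only to see that a
tube of fixed width is slower than the plane, and so a single argument covers
all laws. Next we obtain Busemann limits in a half-plane from the paths crossing
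trick of Alm and Wierman \cite{AW}, as it is used in \cite{ADH,DH17}. Finally we
show that these limits are attained. This step adapts the density and
modification arguments of \cite{LN} and \cite[Section 4]{ADH}. We apply them to
classes of boundary points rather than to geodesics, which makes ties harmless.

Some limitations should be noted. We do not prove strict convexity, so we do not
show that the limiting geodesics have an asymptotic direction. Independence is
essential to the method, since ergodic weights can produce polygonal limit
shapes \cite{HM}. So is the dimension. On $\Z^3$, if the minimum of the support
is a positive atom of mass close to one, the time constant is a multiple of the
$\ell^1$ norm on the segments from $(1,1,0)$ to $(1,1,\pm1)$, and the shape has
a ridge. We say nothing about convergence in dimensions three and higher.

\subsection{Outline of the paper}
The rest of the Introduction contains the definitions and the main results.
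Section~\ref{sec:tools} states the percolation estimates and the existence
result for stationary cocycles that we need. In Section~\ref{sec:corner} we
prove that the limit shape has no corners. Section~\ref{sec:half} constructs
Busemann limits on the half-plane. In Section~\ref{sec:stab} we show that they
are attained and deduce the main theorems. Appendices~\ref{app:perc}
and~\ref{app:coc} prove the statements of Section~\ref{sec:tools}.

\subsection{Definitions}
Let $F$ be a probability measure on $[0,\infty]$, and let $(\omega_e)$ be
i.i.d.\ with law $F$, indexed by the nearest-neighbor edges of $\Z^2$. Our only
standing assumption is
\begin{equation}\label{eq:ass}
F([0,\infty))>1/2\qquad\text{and}\qquad F\text{ is not a point mass.}
\end{equation}
The first condition says exactly that the edges of finite weight have an
infinite cluster, which we call $\cC$. If all weights are finite, then
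$\cC=\Z^2$.

For a path $\pi$ put $\tau(\pi)=\sum_{e\in\pi}\omega_e$, and let $\tau(x,y)$ be
the infimum of $\tau(\pi)$ over paths from $x$ to $y$. A path attaining the
infimum is a geodesic. For $z\in\cC$, the geodesic graph $\GG_z$ has vertex set
$\cC$, and it contains the directed edge $(x,y)$ when
\[
\tau(x,z)=\omega_{\{x,y\}}+\tau(y,z).
\]
As in \cite{ADH}, a sequence of directed graphs converges if the status of each
directed edge is eventually constant.

If $F(\{0\})<1/2$, there is a norm $g$ on $\R^2$, the time constant, which gives
the linear growth rate of $\tau$ on $\cC$; see Lemma~\ref{lem:cap}. Its unit
ball is the limit shape. We write $|\cdot|$ for the Euclidean norm.

\subsection{Main results}

\begin{theorem}\label{thm:bus}
Assume \eqref{eq:ass} and fix a direction $\theta$. With probability one, for all
$x,y\in\cC$ there are $B_\theta(x,y)\in\R$ and $\delta>0$ such that
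\[
\tau(x,z)-\tau(y,z)=B_\theta(x,y)
\qquad\text{for all $z\in\cC$ with $|z|>1/\delta$ and $|\arg z-\theta|<\delta$.}
\]
\end{theorem}

\begin{remark}
Point masses must be excluded. If all weights equal $1$, then
$\tau(0,z)-\tau(e_2,z)$ is $-1$ at $z=(n,0)$ and $+1$ at $z=(n,1)$.
\end{remark}

The next theorem contains the case $z_n=(n,0)$ of the problem in \cite{ADH}.

\begin{theorem}\label{thm:geo}
Assume \eqref{eq:ass} and fix $\theta$. With probability one there is a directed
graph $\GG^\theta$ such that $\GG_{z_n}\to\GG^\theta$ for every sequence
$z_n\in\cC$ with $|z_n|\to\infty$ and $\arg z_n\to\theta$. Its directed paths
are geodesics. If $F$ has no atom in $[0,\infty)$, then for each $x\in\cC$ the
geodesic from $x$ to $z_n$ converges to an infinite geodesic, and any two of
these limits coalesce.
\end{theorem}

The first step of the proof is the following statement about the shape.

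\begin{theorem}\label{thm:diff}
Assume \eqref{eq:ass} and $F(\{0\})<1/2$. Then $g$ is differentiable on
$\R^2\setminus\{0\}$.
\end{theorem}

\section{Good circuits and stationary cocycles}\label{sec:tools}

The case $F(\{0\})\ge1/2$ is elementary and is treated in
Section~\ref{sec:end}. Until then we assume $F(\{0\})<1/2$.

Fix $M<\infty$ with $F([0,M])>1/2$. Call an edge \emph{good} if its weight is at
most $M$, and let $\cG$ be the infinite good cluster. Fix any norm on $\R^2$,
with closed balls $D(x,s)$. By an \emph{$(x,s)$-circuit} we mean a circuit of at
most $C_0s$ good edges that lies in $D(x,2s)\setminus D(x,s)$ and surrounds
$D(x,s)$.

\begin{lemma}\label{lem:circ}
There are $C_0,C,c>0$ such that, for all $x\in\R^2$ and $s\ge1$, an
$(x,s)$-circuit exists with probability at least $1-Ce^{-cs}$. Moreover, let
$\xi$ have norm one, let $0<\varepsilon<1/4$, and put
$t_j=t_0(1+2\varepsilon)^j$. Then every $(x+t_j\xi,\varepsilon t_j)$-circuit
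meets every $(x+t_{j+1}\xi,\varepsilon t_{j+1})$-circuit.
\end{lemma}

We call a sequence of such circuits a \emph{chain} from $x$ in direction $\xi$.
For fixed $\varepsilon$, an infinite chain exists except with probability
exponentially small in $t_0$.

The next lemma removes the large weights without changing distances in $\cG$.
Related regularizations appear in \cite{CD,CT}.

\begin{lemma}\label{lem:cap}
There are weights $\tw_e\le\omega_e$, which are translation covariant functions
of $\omega$ and have all moments finite, whose passage time $\ttau$ has the
following properties.
\begin{enumerate}
\item[(a)] $\ttau=\tau$ on $\cG\times\cG$, and $\tw=\omega$ along every
$\ttau$-geodesic between vertices of $\cG$.
\item[(b)] There is a norm $g$ with the symmetries of $\Z^2$ such that
$\ttau(0,z)=g(z)+o(|z|)$ almost surely and in $L^1$.
\item[(c)] $\|\max_{|z|\le R}\ttau(0,z)\|_4\le CR$ for $R\ge1$.
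\end{enumerate}
\end{lemma}

By (a), $g$ does not depend on $M$. By (b) and the bound $\tau\ge\ttau$, balls
for $\tau$ are finite. So in any subgraph, two points at finite distance are
joined by a geodesic.

\begin{lemma}\label{lem:straight}
Fix $v\ne0$ and $b,\varepsilon>0$. With probability tending to one as
$w\to\infty$, uniformly in $x\in\R^2$ and $0\le s\le bw$, there is a path from
$D(x,\varepsilon w)$ to $D(x+sv,\varepsilon w)$ that stays within distance
$\varepsilon w$ of the segment $[x,x+sv]$ and has passage time at most
$g(v)s+\varepsilon w$.
\end{lemma}

The last tool is a version of the construction in \cite{H,DH14}.

\begin{lemma}\label{lem:coc}
Let $h$ be a gradient of $g$, or a limit of gradients. On an extension of the
probability space there is a function $B:\Z^2\times\Z^2\to\R$ such that
$(\omega,B)$ is stationary and the following hold.
\begin{enumerate}
\item[(a)] $B(x,y)+B(y,z)=B(x,z)$ and $|B(x,y)|\le\ttau(x,y)\le\tau(x,y)$.
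\item[(b)] The function $\varphi(x)=B(0,x)-h\cdot x$ has mean zero, and
$\max_{|x|\le R}|\varphi(x)|=o(R)$ almost surely and in $L^2$.
\item[(c)] Almost surely there is an infinite self-avoiding path $(\gamma_n)$
whose segment from $\gamma_0$ to $\gamma_n$ has passage time
$B(\gamma_0,\gamma_n)$ for every $n$.
\end{enumerate}
\end{lemma}

We also use two standard inequalities for events of the form ``some path $\pi$
in a given family has $\tau(\pi)\le t(\pi)$,'' with $t$ deterministic. Such
events are positively correlated, by Harris's inequality \cite{Ha}. The
probability that several of them are realized by edge-disjoint paths is at most
the product of their probabilities, by the BK inequality \cite{BK,K}.

\section{Absence of corners}\label{sec:corner}

In this section we prove Theorem~\ref{thm:diff}. Suppose that $g$ is not
differentiable at $v$. Using lattice symmetries and rescaling the weights, we
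may assume that $v=(1,v_2)$, $|v_2|\le1$ and $g(v)=1$. The subdifferential of
$g$ at $v$ is a segment $[h^-,h^+]$ whose endpoints are limits of gradients. Put
\[
r(x)=x_2-v_2x_1,\qquad \ell^\pm(x)=h^\pm\cdot x,\qquad \ell=(\ell^++\ell^-)/2 .
\]
Since $\ell^\pm(v)=1$, we can label the endpoints so that
$\ell^\pm=\ell\pm\kappa r$ with $\kappa>0$. In this section the balls $D(x,s)$
are those of the norm $\max(|\ell|,|r|)$, and $S(t)$ is the tube $\{|r|\le t\}$.

For a path $\pi$ from $x$ to $y$, define
\[
A(\pi)=\tau(\pi)-\ell(y-x),\qquad A^\pm(\pi)=\tau(\pi)-\ell^\pm(y-x).
\]
These are additive under concatenation. The \emph{gain} of $\pi$ is
$\zeta(\pi)=\max\{0,-A^+(\pi),-A^-(\pi)\}$. The corner enters through the
inequality
\begin{equation}\label{eq:corner}
A(\pi)\ \ge\ \kappa\,|r(y-x)|-\zeta(\pi).
\end{equation}

The plan is as follows. For a large width $w$, we take the first length $L(w)$
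at which a tube of width of order $w$ can no longer be crossed cheaply. We show
that paths at this scale have small gain. By \eqref{eq:corner}, a path then pays
both for staying in a tube and for leaving it, and this contradicts $g(v)=1$.

\subsection{Fast crossings of a tube}

\begin{lemma}\label{lem:fast}
Fix $\eta,K>0$. As $w\to\infty$, uniformly in $s,s'\in\R$,
\[
\PP\bigl(\text{some path in $S(Kw)$ from $D(sv,Kw)$ to $D(s'v,Kw)$ has gain at
least $\eta w$}\bigr)\to0 .
\]
\end{lemma}

\begin{proof}
Suppose not. Then for one sign, say $+$, and for arbitrarily large $w$, there
are $s,s'$ for which such a path with $A^+\le-\eta w$ exists with probability at
least some fixed $p>0$. Translate this event by $jke_2$ for $j\ge0$, where
$k=\lceil2Kw\rceil+1$. The translated tubes are disjoint. So the index $J$ of
the first translate that occurs satisfies $\PP(J\ge j)\le(1-p)^j$.

Take $B$ and $\varphi$ from Lemma~\ref{lem:coc} with $h=h^+$. Every path $\pi$
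from $y$ to $y'$ satisfies $\varphi(y')-\varphi(y)\le A^+(\pi)$. Let $x,x'$ be
lattice points nearest to $sv,s'v$, and put
$O_x(R)=\max_{|y-x|\le R}|\varphi(y)-\varphi(x)|$. The path in the $J$th tube
shows that
\begin{equation}\label{eq:osc}
\varphi(x')-\varphi(x)\le-\eta w+O_x(R_J)+O_{x'}(R_J),
\end{equation}
where $R_j=C(j+1)w$ and $C$ depends only on $K$ and the norm. By stationarity
and the Cauchy--Schwarz inequality, each of the last two terms has mean at most
\[
\sum_{j\ge0}\|O_0(R_j)\|_2\,(1-p)^{j/2}.
\]
This is $o(w)$ by Lemma~\ref{lem:coc}(b) and dominated convergence. The left
side of \eqref{eq:osc} has mean zero, a contradiction.
\end{proof}

\subsection{The length $L(w)$}
Let $K\ge1$ and $p_0\in(0,1)$ be constants, to be chosen in
Section~\ref{sec:count}. Let $\cE_w(s)$ be the event that there is a path from
$D(0,w)$ to $D(sv,w)$ that has passage time at most $s+w$ and lies in
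\[
\{|r|\le Kw,\ -Kw\le\ell\le s+Kw\}.
\]
Define $L(w)$ as the least positive integer $s$ with $\PP(\cE_w(s))<p_0$.

\begin{lemma}\label{lem:L}
$L(w)<\infty$ for every $w\ge1$, and $L(w)/w\to\infty$ as $w\to\infty$.
\end{lemma}

\begin{proof}
The second statement follows from Lemma~\ref{lem:straight}. For the first, fix
$w$. Since $F$ is not a point mass, there are finite $\lambda_-<\lambda_+$ with
$F([0,\lambda_-])>0$ and $F([\lambda_+,\infty])>0$.

Let $N$ be a large integer, and consider the part of $S(Kw)$ between the columns
$x_1=2iN$ and $x_1=(2i+1)N$. Join the two columns by a coordinatewise monotone
path running just above the tube. Call $i$ \emph{slow} if two conditions hold.
First, this path and the two column segments from it down to the bottom of the
tube have all weights at most $\lambda_-$. Second, all other edges in this part
of the tube have weight at least $\lambda_+$. These events are independent, and
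their probabilities are bounded below.

A path in the tube that crosses a slow part has a segment between the two
columns made of at least $(1+|v_2|)N-C$ edges of weight at least $\lambda_+$.
That segment can be replaced by a detour of at most $(1+|v_2|)N+C$ edges of
weight at most $\lambda_-$. Here $C$ depends only on $Kw$. For large $N$ each
detour therefore saves at least one unit of time. Thus, except with probability
$o(1)$ as $s\to\infty$, the event $\cE_w(s)$ implies $\tau(x,y)\le s+w-cs$ for
some $x\in D(0,w)$ and $y\in D(sv,w)$, where $c>0$ is fixed. But
$\tau(x,y)\ge\ttau(x,y)=s+o(s)$. Hence $\PP(\cE_w(s))\to0$.
\end{proof}

\subsection{Gains in a box}
From now on $n=L(w)$. Lemma~\ref{lem:fast} concerns paths whose endpoints lie
near two given points. We now allow the endpoints to be anywhere in a box of
length of order $n$.

\begin{prop}\label{prop:gain}
There is $C_2<\infty$, not depending on $K$ or $p_0$, such that for every fixed
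$K_1$,
\[
\PP\bigl(\text{some path in }Q=\{|\ell|\le2n,\ |r|\le K_1w\}\text{ has gain at
least }C_2w\bigr)\to0\qquad\text{as }w\to\infty.
\]
\end{prop}

We will extend a path of large gain to a crossing of a tube. The following claim
provides the extension. We state it for the sign $+$; the same proof works for
the sign $-$.

\begin{claim}\label{cl:app}
There is $C_1$, not depending on $K$, $K_1$ or $p_0$, and there are $K_2<\infty$
and $c>0$, such that the following holds for large $w$ and every vertex
$y\in Q$. With probability at least $c$ there is a path in $S(K_2w)$ from
$D(-3nv,K_2w)$ to $y$ with $A^+\le C_1w$, all of whose vertices other than $y$
lie in $P_y=\{x:\ell^+(x)<\ell^+(y)\}$.
\end{claim}

\begin{proof}
Put $b=(1+\kappa)(K+7)$ and $\varepsilon=1/(5(1+\kappa))$. Choose an integer
$\sigma$ such that $x_0=y-(\sigma+bw)v$ has $|\ell(x_0)+3n|\le1$. Since
$n/w\to\infty$, we can write $\sigma=s_1+\dots+s_6$ with integers
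$n/7\le s_i<n$. Let $x_i=x_{i-1}+s_iv$, so that $x_6=y-bwv$. Fix a large
constant $t_0$, let $t_j=t_0(1+2\varepsilon)^j$, and let $t_J$ be the last of
these that is at most $w$. Consider the following events.
\begin{enumerate}
\item[(1)] For $1\le i\le6$, the translate of $\cE_w(s_i)$ by a lattice point
nearest to $x_{i-1}$ occurs.
\item[(2)] For $1\le i\le6$, there is an $(x_i,2w)$-circuit.
\item[(3)] There is a path as in Lemma~\ref{lem:straight} along the segment from
$x_6$ to $y-t_Jv$, with $\varepsilon/2$ in place of $\varepsilon$.
\item[(4)] There are $(y-t_jv,\varepsilon t_j)$-circuits for $0\le j\le J$.
\item[(5)] All edges are good on a fixed lattice path of bounded length that
goes from $y$ into $D(y-t_0v,\varepsilon t_0)$ and lies in $P_y\cup\{y\}$.
\end{enumerate}
Each event in (1) has probability at least $p_0$, because $s_i<L(w)$. The others
have probability bounded below, by Lemmas~\ref{lem:circ}
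and~\ref{lem:straight}. All of them are decreasing, so they occur together with
probability at least some $c>0$.

By the choice of $b$ and $\varepsilon$, all these paths and circuits lie in
$P_y\cup\{y\}$, and they lie in $S(K_2w)$ for a suitable $K_2$. Their union is
connected. Indeed, each circuit in (2) meets the two paths that end near its
center. The path in (3) meets the last circuit in (4), consecutive circuits in
(4) meet, and the first of them meets the path in (5).

The union therefore contains a path from $D(x_0,2w)$ to $y$. The paths in (1)
and (3) have total time at most $\sigma+bw+7w$. The remaining edges are good,
and there are at most $Cw$ of them, with $C$ independent of $K$, $K_1$ and
$p_0$. Along our path, $\ell^+$ increases by at least $\sigma+bw-2(1+\kappa)w$.
This proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gain}]
Take $C_2=2C_1+1$. Suppose that, for arbitrarily large $w$, a path in $Q$ with
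$A^+\le-C_2w$ exists with probability at least $p>0$. Pass to a subpath along
which the increase of $\ell^+$ is largest. This does not increase $A^+$. The
subpath is a \emph{bridge}: on it, $\ell^+$ is minimal at the first vertex and
maximal at the last.

List the vertices of $Q$ by decreasing value of $\ell^+$. Let $Y$ be the first
one at which a bridge in $Q$ with $A^+\le-C_2w$ starts. The event $\{Y=y\}$
depends only on edges with no endpoint in $P_y$. It is therefore independent of
the event in Claim~\ref{cl:app}. Summing over $y$, we find that the following
has probability at least $cp$: there is a path in $S(K_2w)$ from $D(-3nv,K_2w)$
to a vertex $y'\in Q$, with $A^+\le(C_1-C_2)w$, on which $\ell^+$ is maximal at
$y'$.

Now list the vertices of $Q$ by increasing value of $\ell^+$, and let $Y'$ be the
first such $y'$. The event $\{Y'=y'\}$ depends only on edges contained in
$\{\ell^+\le\ell^+(y')\}$. Apply the claim again, reflected through the origin.
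With probability at least $c^2p$ we obtain a path in $S(K_2w)$ from
$D(-3nv,K_2w)$ to $D(3nv,K_2w)$ with $A^+\le(2C_1-C_2)w=-w$. This contradicts
Lemma~\ref{lem:fast}. The argument for $A^-$ is the same.
\end{proof}

Let $\delta_w$ be the probability in Proposition~\ref{prop:gain}, and put
$C_3=C_2+1$. On a single edge $A^\pm$ is bounded below by a constant. So for
large $w$, a self-avoiding path with $A^\pm\le-jC_3w$ contains $j$ edge-disjoint
subpaths with $A^\pm\le-C_2w$. The BK inequality gives
\begin{equation}\label{eq:tail}
\PP(\text{some path in $Q$ has gain at least }jC_3w)\le2\delta_w^{\,j},\qquad j\ge1 .
\end{equation}

\subsection{Deriving a contradiction}\label{sec:count}

We first fix the constants. Put
\[
K=C_2+2+\frac{2C_2+1}{\kappa},\qquad K'=\frac{2(C_3+1)}{\kappa},\qquad K_1=K'+2 .
\]
Let $N_j$ be the number of integers of absolute value at most $(j+2)/\kappa+1$.
Choose $j_0\ge0$, then $p_0$, and then $a\in(0,1)$, so that
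\begin{equation}\label{eq:const}
\begin{gathered}
\sum_{j>j_0}N_je^{-j}<\frac18,\qquad e\,p_0\sum_{j=-1}^{j_0}N_j<\frac18,\\
3\Bigl(\frac{2K'}a+5\Bigr)e^{-1/a}<\frac18,\qquad
(j_0+3)\Bigl(1+\frac1\kappa\Bigr)a<\frac12 .
\end{gathered}
\end{equation}
Write $u=aw$. The width $w$ will be taken large at the end.

\subsubsection{Cutting a path into pieces}
Consider a self-avoiding path from the origin. Each piece will have a state
$(k,c)\in\Z^2$. If the piece starts at $x$, then $c=\lfloor r(x)/u\rfloor$. The
first piece has $k=0$. A piece ends at its first vertex $z$ for which one of the
following holds, the earlier alternatives having priority:
\begin{itemize}
\item $\ell(z)\ge(k+1)n$, a \emph{forward} exit, after which $k$ increases by one;
\item $\ell(z)\le(k-1)n$, a \emph{backward} exit, after which $k$ decreases by one;
\item $|r(z-x)|\ge K'w$, a \emph{side} exit, after which $k$ is unchanged.
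\end{itemize}
Let $o$ be a lattice point nearest to the point with $(\ell,r)=(kn,cu)$. Then
the piece lies in $o+Q$, and it changes $c$ by at most $K'/a+2$.

Call a piece \emph{regular} if it ends with a forward exit and does not
immediately follow a side exit. Along a regular piece $\ell$ increases by
$n+O(1)$. There are three kinds of irregular pieces.
\begin{itemize}
\item A piece with a side exit has $A\ge\kappa K'w-\zeta$, by \eqref{eq:corner}.
\item A piece with a backward exit that does not follow a side exit has
$A\ge n-O(1)\ge\kappa K'w$.
\item Every other irregular piece immediately follows a side exit, and has
$A\ge-\zeta$.
\end{itemize}
Let each side exit share its surplus $\kappa K'w=2(C_3+1)w$ equally with the
next piece. Then, for the first $m$ pieces of any path,
\begin{equation}\label{eq:acc}
\sum A\ \ge\ \sum_{\rm regular}A+\sum_{\rm irregular}\bigl((C_3+1)w-\zeta\bigr).
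\end{equation}

\subsubsection{Labels and scores}
We give each piece a label, consisting of its change of state, a type, and an
integer $j$. The label determines a \emph{score}. Together with the state, it
also determines an event that the piece realizes. The \emph{weight} of the label
is the probability of this event multiplied by $e^{-\rm score}$. We show that,
for large $w$, the weights of all labels sum to at most $1/2$ in every state.

\emph{Type 1: irregular pieces.} Let $j=\lfloor\zeta/(C_3w)\rfloor$, with score
$(1-jC_3)/a$. The event is that some path in $o+Q$ has gain at least $jC_3w$. By
\eqref{eq:tail} the total weight is at most
\[
3\Bigl(\frac{2K'}a+5\Bigr)e^{-1/a}\Bigl(1+2\sum_{j\ge1}\delta_w^{\,j}e^{jC_3/a}\Bigr),
\]
which is less than $1/8$ for large $w$.

\emph{Type 2: regular pieces with $\zeta\ge u$.} Take the same $j$, with score
$-(j+1)C_3/a$. The event is that some path in $o+Q$ from $D(o,K_1w)$ to
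$D(o+nv,K_1w)$ has gain at least $\max(u,jC_3w)$. For $j=0$ its probability
tends to zero by Lemma~\ref{lem:fast}, and for $j\ge1$ it is at most
$2\delta_w^{\,j}$. The total weight tends to zero.

\emph{Type 3: regular pieces with $\zeta<u$.} Let $j=\lfloor A/u\rfloor$, with
score $j$. By \eqref{eq:corner} we have $j\ge-1$, and $r$ changes by less than
$(j+2)u/\kappa$. So there are at most $N_j$ possible changes of state. For
$j>j_0$ we use the sure event, and the total weight is less than $1/8$.

For $j\le j_0$, the last condition in \eqref{eq:const} shows that the piece
realizes the following event $\mathcal H$: there is a path $\pi$ in $o+Q$ from
$D(o,w)$ to $D(o+nv,w)$ with $\tau(\pi)\le n+w$ and $A(\pi)\le w$. We claim that
\begin{equation}\label{eq:H}
\PP(\mathcal H)<p_0+\delta_w .
\end{equation}
Suppose that $\mathcal H$ occurs and that no path in $o+Q$ has gain $C_2w$ or
more. Split $\pi$ at any vertex into two parts. Each part has $A\ge-C_2w$, and
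so each part has $A\le(C_2+1)w$. By \eqref{eq:corner}, $r$ changes by at most
$(2C_2+1)w/\kappa$ along either part. Since $\tau\ge0$, the function $\ell$
decreases by at most $(C_2+1)w$ along either part. By the choice of $K$, the
path $\pi$ then realizes the translate of $\cE_w(n)$ by $o$. That event has
probability less than $p_0$ because $n=L(w)$, which proves \eqref{eq:H}. Hence
these labels also have total weight less than $1/8$ for large $w$.

\subsubsection{Conclusion}
Fix $w$ so large that the total weight is at most $1/2$. The pieces of a
self-avoiding path are edge-disjoint. Apply the BK inequality and sum over
sequences of labels. The probability that some path has $m$ initial pieces of
total score at most $m/2$ is at most $e^{m/2}2^{-m}$, which is summable. By
\eqref{eq:acc}, the sum of $A$ over the pieces is at least $u$ times their total
score. So almost surely, for all large $m$, the first $m$ pieces of every
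self-avoiding path from the origin have $\sum A\ge mu/2$.

Suppose that $0\in\cG$, which has positive probability. Choose $z_N\in\cG$ with
$z_N=Nv+o(N)$. By Lemma~\ref{lem:cap}, a geodesic from $0$ to $z_N$ has
$A=o(N)$. However, it consists of at least $N/n-o(N)$ pieces, followed by an
incomplete piece with $A\ge-3n$. Thus it has $A\ge Nu/(2n)-o(N)$. This
contradiction proves Theorem~\ref{thm:diff}. \qed

\section{Busemann limits on the half-plane}\label{sec:half}

By Theorem~\ref{thm:diff}, the function $s\mapsto\partial_1g(s,1)$ is
continuous. It is nondecreasing, with limits $\pm g(e_1)$ at $\pm\infty$. For
$|t|<g(e_1)$, put
\[
I_t=\{s:\partial_1g(s,1)=t\}.
\]
These are nonempty compact intervals. They are disjoint and move to the right as
$t$ increases. We write $z\to I_t$ if $z_2\to+\infty$ and the distance from
$z_1/z_2$ to $I_t$ tends to zero.

The gradient $h(t)=\nabla g(s,1)$ is the same for all $s\in I_t$. Its first
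coordinate is $t$. Its second coordinate $g(s,1)-ts$ is positive, since
$g(s,1)\ge|s|g(e_1)$. By reflection symmetry, it follows that a nonzero vector
$x$ satisfies $h(t)\cdot x=g(x)$ only if $x_2>0$ and $x_1/x_2\in I_t$.

Let $\HH=\Z\times\Z_{\ge0}$, and let $\tau_\HH$ be the passage time along paths
in $\HH$. The edges of finite weight in $\HH$ have a unique infinite cluster
$\cC_\HH$. Let $\Lambda$ be the set of its vertices on the horizontal axis,
regarded as a subset of $\Z$. This set is stationary and ergodic, with positive
density. For $k,l\in\Lambda$ and $z\in\cC_\HH$, define
\[
f_z(k,l)=\tau_\HH(k,z)-\tau_\HH(l,z).
\]

\subsection{Paths crossing}
Fix $t$, and take $B$ and $\gamma$ from Lemma~\ref{lem:coc} with $h=h(t)$. We
use the following consequence of Lemmas~\ref{lem:cap}(b) and~\ref{lem:coc}(b).
If $x$ is fixed, $|y_n|\to\infty$, and $\ttau(x,y_n)-B(x,y_n)$ is bounded, then
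$g(y_n)=h(t)\cdot y_n+o(|y_n|)$, and so $y_n\to I_t$. In particular
$\gamma_n\to I_t$. After deleting an initial segment, we may assume that
$\gamma$ lies in $\cC_\HH$.

\begin{lemma}\label{lem:cross}
Almost surely, $b^t(k,l)=\lim_nf_{\gamma_n}(k,l)$ exists for all
$k,l\in\Lambda$, and the following hold for each $k\in\Lambda$.
\begin{enumerate}
\item[(a)] $b^t(k,l)\le tl+o(|l|)$ as $l\to\pm\infty$.
\item[(b)] If $s<\min I_t$, there is $R$ such that $f_z(k,l)\le b^t(k,l)$ for
all $l>k$ and all $z\in\cC_\HH$ with $z_2\ge R$ and $z_1\le sz_2$.
\item[(c)] If $s>\max I_t$, there is $R$ such that $f_z(k,l)\le b^t(k,l)$ for
all $l<k$ and all $z\in\cC_\HH$ with $z_2\ge R$ and $z_1\ge sz_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quantity $\tau_\HH(k,\gamma_n)-B(k,\gamma_n)$ is nonnegative and
nonincreasing in $n$. Call its limit $E_k$. Then
$b^t(k,l)=B(k,l)+E_k-E_l\le B(k,l)+E_k$, which gives (a).

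Let $\gamma^k$ be a subsequential limit of self-avoiding $\tau_\HH$-geodesics
from $k$ to $\gamma_n$. A vertex $y$ of $\gamma^k$ satisfies
$\tau_\HH(k,y)+\tau_\HH(y,\gamma_n)=\tau_\HH(k,\gamma_n)$ for infinitely many
$n$. Consequently
\begin{equation}\label{eq:ray}
\tau_\HH(k,y)-B(k,y)\le E_k
\quad\text{and}\quad
\tau_\HH(k,y)-\tau_\HH(l,y)\le b^t(k,l)\ \text{ for all }l\in\Lambda.
\end{equation}
By the first inequality, $y\to I_t$ along $\gamma^k$.

Join $\gamma^k$ to the vertical half-line going down from $k$. The resulting
curve divides the plane into a left and a right component. A point $l>k$ lies on
the curve or in the right component. For large $R$, every $z$ as in (b) lies in
the left component. So a $\tau_\HH$-geodesic from $l$ to $z$ meets $\gamma^k$ at
some vertex $y$, and
\[
f_z(k,l)\le\tau_\HH(k,y)+\tau_\HH(y,z)-\tau_\HH(l,y)-\tau_\HH(y,z)\le b^t(k,l)
\]
by \eqref{eq:ray}. This proves (b), and (c) is its mirror image.
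\end{proof}

\subsection{Existence of the limits}

\begin{prop}\label{prop:lim}
For each fixed $t$, almost surely the limit
$f^t(k,l)=\lim_{z\to I_t}f_z(k,l)$ exists for all $k,l\in\Lambda$, and it equals
$b^t(k,l)$. If $t_j\downarrow t$, then almost surely
$f^{t_j}(k,l)\downarrow f^t(k,l)$ for all $k<l$. If $t_j\uparrow t$, the same
holds with increasing convergence.
\end{prop}

\begin{proof}
For $k\in\Lambda$, let $k^+$ be the next point of $\Lambda$. Let $X_k^+$ and
$X_k^-$ be the upper and lower limits of $f_z(k,k^+)$ as $z\to I_t$. Set
$X_k^\pm=0$ for $k\notin\Lambda$. These are stationary functions of the weights
in $\HH$.

Take $t''<t<t'$. By parts (b) and (c) of Lemma~\ref{lem:cross},
\[
b^{t''}(k,k^+)\le X_k^-\le X_k^+\le b^{t'}(k,k^+).
\]
Summing over $k$ and using part (a), we obtain almost surely
\begin{equation}\label{eq:sums}
\sum_{0\le k<N}X_k^+\le t'N+o(N),\qquad
\sum_{-N\le k<0}X_k^-\ge t''N-o(N).
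\end{equation}
The second sum has the same law as $\sum_{0\le k<N}X_k^-$. So for every
$\varepsilon>0$, with probability tending to one,
\[
\sum_{0\le k<N}(X_k^+-X_k^-)\le(t'-t''+\varepsilon)N .
\]
The terms are nonnegative, so the ergodic theorem gives
$\E(X_0^+-X_0^-)\le t'-t''$. Letting $t'$ and $t''$ tend to $t$ shows that
$X_k^+=X_k^-$. By additivity the limit $f^t$ exists for all pairs. It equals
$b^t$ because $\gamma_n\to I_t$.

For $t''<t'$, parts (b) and (c) also give $f^{t''}(k,l)\le f^{t'}(k,l)$ when
$k<l$. The bounds \eqref{eq:sums} hold with $f^{t'}(k,k^+)$ in place of $X_k^+$
and $f^{t''}(k,k^+)$ in place of $X_k^-$. The same argument yields
\[
\E\bigl[f^{t'}(0,0^+)-f^{t''}(0,0^+);\ 0\in\Lambda\bigr]\le t'-t'' ,
\]
and the remaining statements follow.
\end{proof}

\subsection{Localization of the last entrance}
Paths that start below $\HH$ will be split at their last entrance into $\HH$.
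The next lemma keeps the entrance point in a finite set.

\begin{lemma}\label{lem:loc}
Fix $t$. There is an open interval $U\supset I_t$ for which the following holds
almost surely. Let $x\in\Z^2$ and $k\in\Lambda$. Then there is $R$ such that
\[
\ttau(x,l)+f_z(l,k)\to+\infty\qquad\text{as }|l|\to\infty\text{ in }\Lambda,
\]
uniformly over $z\in\cC_\HH$ with $z_2\ge R$ and $z_1/z_2\in U$.
\end{lemma}

\begin{proof}
Take $-g(e_1)<t''<t<t'<g(e_1)$. Let the closure of $U$ lie strictly between
$I_{t''}$ and $I_{t'}$. For $z$ as in the statement, Lemma~\ref{lem:cross} gives
\[
f_z(l,k)=-f_z(k,l)\ge-\max(|t'|,|t''|)\,|l|-o(|l|),
\]
uniformly in $z$. On the other hand, $\ttau(x,l)=g(e_1)|l|+o(|l|)$.
\end{proof}

\section{Stabilization}\label{sec:stab}

The main work of this section is to show that the monotone limits in
Proposition~\ref{prop:lim} are attained.

\begin{prop}\label{prop:att}
Fix $t$ and a sequence $t_j\downarrow t$ or $t_j\uparrow t$. Almost surely, for
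all $k,l\in\Lambda$, we have $f^{t_j}(k,l)=f^t(k,l)$ for all large $j$.
\end{prop}

By reflection we may assume that $t_j\downarrow t$. Write $k\sim l$ if
$f^{t_j}(k,l)=f^t(k,l)$ for all large $j$. The function $f^{t_j}-f^t$ is
additive, and it is nonnegative on pairs $k<l$. So $\sim$ is an equivalence
relation whose classes are intervals of $\Lambda$. Put
\[
\alpha=\PP(0\in\Lambda,\ 0\not\sim0^+).
\]
We must show that $\alpha=0$, and we assume for a contradiction that
$\alpha>0$. By ergodicity all classes are then finite, and $\alpha$ is their
density. The classes are determined by the weights in $\HH$.

\subsection{Every class is reached from below}
Fix $k_0\in\Lambda$ and set $V^s(l)=f^s(l,k_0)$. Write $V=V^t$. For $m\ge1$, let
$\HH_m=\HH-me_2$. Define $\Lambda_m$, $f^s_m$ and the classes of $\Lambda_m$ on
the boundary of $\HH_m$ in the same way as for $\HH$. By translation invariance,
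these classes also have density $\alpha$.

For $x\in\Lambda_m$ and $l\in\Lambda$, let $c(x,l)$ be the least passage time of
a path in $\HH_m$ from $x$ to $l$ whose last edge is $\{l-e_2,l\}$. Call $l$ an
\emph{optimal entrance} for $x$ if it minimizes $c(x,l)+V(l)$. This notion does
not depend on $k_0$.

\begin{lemma}\label{lem:onto}
For each $m\ge1$, almost surely every class of $\Lambda$ contains an optimal
entrance for some $x\in\Lambda_m$.
\end{lemma}

\begin{proof}
For $z\in\cC_\HH$, splitting at the last entrance into $\HH$ gives
\[
\tau_{\HH_m}(x,z)-\tau_\HH(k_0,z)=\min_{l\in\Lambda}\bigl[c(x,l)+f_z(l,k_0)\bigr].
\]
We have $c(x,l)\ge\ttau(x,l)$, and $I_{t_j}\subset U$ for large $j$, so
Lemma~\ref{lem:loc} applies. Let $z\to I_s$, where $s=t$, or $s=t_j$ with $j$
large. We obtain $f^s_m(x,x')=V_m^s(x)-V_m^s(x')$, where
\[
V_m^s(x)=\min_{l\in\Lambda}\bigl[c(x,l)+V^s(l)\bigr].
\]
Moreover, the minimizers lie in a finite set that does not depend on $s$.

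Let $\rho(x)$ be the rightmost optimal entrance for $x$. Since $V^{t_j}\to V$
pointwise, for large $j$ every minimizer for $s=t_j$ is an optimal entrance. The
function $V^{t_j}-V$ is nonincreasing on $\Lambda$. Hence, for large $j$,
\[
V_m^{t_j}(x)-V_m^t(x)=(V^{t_j}-V)(\rho(x)).
\]
It follows that $x\sim x'$ if and only if $\rho(x)\sim\rho(x')$. Thus $\rho$
induces an injection from the classes of $\Lambda_m$ to those of $\Lambda$, and
this injection commutes with horizontal translations.

Send unit mass from the leftmost point of each class of $\Lambda_m$ to the
leftmost point of its image. By stationarity the expected masses sent and
received per site are equal, so the image has density $\alpha$. This is the
density of all classes of $\Lambda$, so almost surely no class is missed.
\end{proof}

\subsection{Edge modification}
Let $I$ be the class of the first nonnegative point of $\Lambda$. We use the
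weights below $\HH$, which are independent of $I$ and $V$, to contradict
Lemma~\ref{lem:onto}.

If $F(\{\infty\})>0$, then with positive probability all edges $\{l-e_2,l\}$
with $l\in I$ have infinite weight. In that case $I$ contains no optimal
entrance, and we are done. So assume that all weights are finite. Then
$\Lambda=\Z$.

\begin{claim}\label{cl:par}
There are deterministic integers $l_1<l_2$ and finite numbers
$\lambda_-<\lambda_+$, with $F([0,\lambda_-])>0$ and $F([\lambda_+,\infty))>0$,
such that with positive probability $I\subset(l_1,l_2)$ and, for all $l\in I$,
\begin{align}
V(l_i)-V(l)&<\lambda_+|l-l_i|,&&i=1,2,\label{eq:m1}\\
\tau_\HH(y,l)&<\lambda_+(|y-l|+2),&&l_1<y<l_2.\label{eq:m2}
\end{align}
\end{claim}

\begin{proof}
It is enough to find random choices from a countable set. If the support of $F$
is unbounded, take $l_1,l_2$ adjacent to $I$, take $\lambda_-=M$, and let
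$\lambda_+$ be a large integer.

Otherwise let $\lambda^*$ be the maximum of the support. Put
$\lambda_-=\E\omega_e<\lambda^*$ and $\lambda_0=(\lambda_-+\lambda^*)/2$. We have
$V(l_i)-V(l)\le\tau_\HH(l_i,l)$, which is at most the sum of the weights on the
axis between $l_i$ and $l$. By the law of large numbers, \eqref{eq:m1} holds
with $\lambda_0$ in place of $\lambda_+$ once $l_1$ and $l_2$ are far enough
from $I$. Now choose a rational $\lambda_+\in(\lambda_0,\lambda^*)$ with
$(\lambda^*-\lambda_+)(l_2-l_1)<2\lambda_+$. Then \eqref{eq:m2} follows from
$\tau_\HH(y,l)\le\lambda^*|y-l|$.
\end{proof}

Choose $m\ge2$ with
\begin{equation}\label{eq:m3}
(\lambda_+-\lambda_-)m>(\lambda_++\lambda_-)(l_2-l_1),
\end{equation}
and let $\mathcal R=[l_1,l_2]\times[-m,0]$. Require that the edges on the left,
right and bottom sides of $\mathcal R$ have weight at most $\lambda_-$. Require
also that every edge with an endpoint in the interior of $\mathcal R$ has weight
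at least $\lambda_+$. None of these edges lies in $\HH$. So with positive
probability this happens together with the event of Claim~\ref{cl:par}.

Suppose that, on this event, some $l\in I$ is an optimal entrance for some
$x\in\Lambda_m$. Take a path attaining $c(x,l)$. Its final segment $\pi$ runs
through the interior of $\mathcal R$ from a vertex $y\in\partial\mathcal R$ to
$l$. There are three cases.

\begin{enumerate}
\item[(1)] The vertex $y$ is on the vertical side below $l_i$, at depth $d\ge1$.
Then $\tau(\pi)\ge\lambda_+(|l-l_i|+d)$. Going straight up from $y$ to $l_i$
costs at most $\lambda_-d$. By \eqref{eq:m1}, $l_i$ is a strictly better
entrance than $l$.
\item[(2)] The vertex $y$ is on the bottom side. Then $\tau(\pi)\ge\lambda_+m$.
Following the boundary from $y$ to $l_1$ costs at most $\lambda_-(l_2-l_1+m)$.
By \eqref{eq:m1} and \eqref{eq:m3}, $l_1$ is strictly better than $l$.
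\item[(3)] The vertex $y$ is on the top side. Then
$\tau(\pi)\ge\lambda_+(|y-l|+2)$. By \eqref{eq:m2}, replacing $\pi$ with a
geodesic in $\HH$ gives a strictly faster path to $l$. Its last entrance $l'$
into $\HH$ satisfies $c(x,l')+\tau_\HH(l',l)<c(x,l)$. Since
$V(l')\le\tau_\HH(l',l)+V(l)$, the point $l'$ is strictly better than $l$.
\end{enumerate}

So $I$ contains no optimal entrance. This contradicts Lemma~\ref{lem:onto} and
proves Proposition~\ref{prop:att}. \qed

\subsection{Proofs of Theorems~\ref{thm:bus} and~\ref{thm:geo}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:bus}]
Suppose first that $F(\{0\})\ge1/2$. By Harris's theorem \cite{Ha}, applied on
the dual lattice, $x$ and $y$ are surrounded by a circuit $O$ of edges of weight
zero. For $z$ outside it, $\tau(x,z)-\tau(y,z)=\tau(x,O)-\tau(y,O)$, which does
not depend on $z$.

Now let $F(\{0\})<1/2$, and let $h$ be the gradient of $g$ in direction
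$\theta$. By symmetry we may assume that $h_2\ge|h_1|$, so that $h_2>0$. Then
$|h_1|<g(e_1)$. Indeed, otherwise $h$ would be a subgradient at $\pm e_1$, where
the gradient is horizontal by symmetry. Since $h_2>0$, the direction $\theta$
points into the upper half-plane, and $\cot\theta\in I_t$ for $t=h_1$. Say that
a statement holds \emph{eventually} if it holds for all $z$ with $|z|>1/\delta$
and $|\arg z-\theta|<\delta$, for some $\delta>0$.

Let $k<l$ be in $\Lambda$. By Proposition~\ref{prop:att} there are $t''<t<t'$,
taken from two fixed sequences, with $f^{t''}(k,l)=f^t(k,l)=f^{t'}(k,l)$. By
Lemma~\ref{lem:cross}, eventually $f^{t''}(k,l)\le f_z(k,l)\le f^{t'}(k,l)$.
Hence
\begin{equation}\label{eq:const2}
f_z(k,l)=f^t(k,l)\qquad\text{eventually, for }z\in\cC_\HH.
\end{equation}

Next, apply Lemma~\ref{lem:circ} to the vertical chain from $(z_1,0)$ with
$t_0=z_2$. By the Borel--Cantelli lemma, eventually $z$ is surrounded by a
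circuit that belongs to $\cC_\HH$. So eventually every $z\in\cC$ lies in
$\cC_\HH$.

Finally let $x,y\in\cC$. All of the above holds almost surely for every vertical
translate of $\HH$, so we may assume that $x$ and $y$ lie below $\HH$. Fix
$k\in\Lambda$. For $z\in\cC_\HH$,
\[
\tau(x,z)-\tau_\HH(k,z)=\min_{l\in\Lambda}\bigl[\tau(x,l)+f_z(l,k)\bigr].
\]
By Lemma~\ref{lem:loc}, eventually the minimum can be restricted to a fixed
finite set. By \eqref{eq:const2} it is then eventually constant. The same is
true for $y$, and subtracting proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geo}]
The edge $(x,y)$ belongs to $\GG_z$ exactly when
$\tau(x,z)-\tau(y,z)=\omega_{\{x,y\}}$. By Theorem~\ref{thm:bus}, its status is
eventually constant. So $\GG_{z_n}$ converges to the graph $\GG^\theta$ of edges
with $B_\theta(x,y)=\omega_{\{x,y\}}$. A directed path from $x$ to $y$ in this
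graph has passage time $B_\theta(x,y)\le\tau(x,y)$, so it is a geodesic.

If $F$ has no atom in $[0,\infty)$, then geodesics in $\cC$ are unique. Every
vertex other than $z$ has out-degree one in $\GG_z$, so the geodesic from $x$ to
$z_n$ converges. Let $\pi_n$ and $\pi_n'$ be the geodesics from $x$ and $y$ to
$z_n$, stopped where they first meet. Then
$\tau(\pi_n)-\tau(\pi_n')=B_\theta(x,y)$ for large $n$. Almost surely, distinct
pairs of such paths give distinct differences. So the pair $(\pi_n,\pi_n')$ is
eventually constant, and the limiting geodesics coalesce.
\end{proof}

\begin{remark}
When $F(\{0\})<1/2$, the proof of Theorem~\ref{thm:bus} applies with $\tau_\HH$
in place of $\tau$ for every upward direction in which $\nabla g$ is not
horizontal. In particular, the half-plane geodesic graphs with targets $(0,n)$
converge. This is another case left open in \cite{ADH}.
\end{remark}

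\appendix

\section{Good circuits and capped weights}\label{app:perc}

\begin{proof}[Proof of Lemma~\ref{lem:circ}]
In supercritical planar percolation, a rectangle with sides of order $s$ has at
least $cs$ edge-disjoint open crossings, except with probability exponentially
small in $s$. This is \cite[Lemma 11.22]{G}, whose proof applies to any fixed
aspect ratio. The shortest of these crossings has $O(s)$ edges. A bounded number
of such crossings, in suitably placed rectangles, contain an $(x,s)$-circuit.

For the second statement, the two centers are at distance $2\varepsilon t_j$, so
both circuits surround their midpoint. If the circuits were disjoint, one would
surround the other. But each inner ball contains a point at distance at least
$3\varepsilon t_j$ from the other center. Both outer radii are at most
$2\varepsilon(1+2\varepsilon)t_j<3\varepsilon t_j$, so this is impossible.
\end{proof}

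\begin{proof}[Proof of Lemma~\ref{lem:cap}]
Regard $\cG$ as a plane graph. An infinite chain belongs to $\cG$. So by
Lemma~\ref{lem:circ}, the diameter of the face containing a given point has an
exponential tail. The boundary of each face is connected, because $\cG$ is
connected. If $e$ is not an edge of $\cG$, then its interior lies in a face. Let
$N_e$ be the number of edges on the boundary of that face, and set
\[
\tw_e=\min(\omega_e,\ MN_e+1).
\]
For edges of $\cG$ set $\tw_e=\omega_e$. These weights have all moments.

A path between vertices of $\cG$ consists of edges of $\cG$ and excursions
through faces. An excursion containing an edge with $\tw_e<\omega_e$ is strictly
slower than a path along the boundary of its face. This gives (a).

For (c), take $R=2^k$ and join $0$ to $z$ through successive dyadic
approximations of $z$. At scale $2^j$ there are $O(4^{k-j})$ possible steps, each
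with passage time $O(2^j)$ in $L^4$. So the maximum in (c) has $L^4$ norm at
most $C\sum_{j\le k}4^{(k-j)/4}2^j\le C'2^k$.

The weights $\tw$ are stationary and ergodic, with more than two moments.
Boivin's shape theorem \cite{B} gives the almost sure statement in (b) for some
seminorm $g$, and (c) gives convergence in $L^1$. Finally,
$\tw_e\ge\min(\omega_e,1)$. The latter weights have a positive time constant
because $F(\{0\})<1/2$ \cite[Theorem 6.1]{K}. So $g$ is a norm.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:straight}]
Divide the segment into $k$ equal parts, with $k$ large and fixed. Let $x_i$ be
a vertex of $\cG$ nearest to the $i$th division point. Its distance from that
point is tight. By stationarity and Lemma~\ref{lem:cap}(b),
\[
\max_i\ \sup_z\ \frac{|\ttau(x_i,z)-g(z-x_i)|}{w+|z-x_i|}\to0
\qquad\text{in probability.}
\]
So with probability tending to one, a $\ttau$-geodesic from $x_i$ to $x_{i+1}$
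has time $g(v)s/k+o(w)$ and stays within distance $Cbw/k$ of $x_i$. By
Lemma~\ref{lem:cap}(a) it has the same time for $\tau$. Concatenating these
geodesics gives the required path.
\end{proof}

\section{Stationary cocycles}\label{app:coc}

\begin{proof}[Proof of Lemma~\ref{lem:coc}]
Let $g$ be differentiable at $v$, and let $Q$ be a small axis-parallel square
centered at $v$. Choose $Z$ uniformly from $nQ\cap\Z^2$, independently of
$\omega$, and put $B(x,y)=\ttau(x,Z)-\ttau(y,Z)$. The laws of $(\omega,\tw,B)$
are tight. Any subsequential limit as $n\to\infty$ is stationary, because
translating $Z$ by a fixed vector changes its law by $o(1)$ in total variation.

The following two properties are closed and hold in the limit.
\begin{enumerate}
\item[(i)] $B$ is additive, and $|B(x,y)|\le\tw_{\{x,y\}}$ on every edge.
\item[(ii)] For every $x$ and $R$, there is a self-avoiding path of $R$ edges
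from $x$ on each step $(y,y')$ of which $B(y,y')=\tw_{\{y,y'\}}$.
\end{enumerate}
The mean of $B(0,e_i)$ is the average of
$\E\ttau(0,z)-\E\ttau(0,z-e_i)$ over $z\in nQ\cap\Z^2$. This sum telescopes, and
by Lemma~\ref{lem:cap}(b) it converges to the average of $\partial_ig$ over $Q$.
Means pass to the limit by (i). Now take further subsequential limits, first
shrinking $Q$ to $v$ and then letting $\nabla g(v)\to h$. We obtain a stationary
law that satisfies (i), (ii) and $\E B(0,x)=h\cdot x$.

Property (i) gives (a). By (ii) and compactness, from any vertex of $\cG$ there
is an infinite self-avoiding path along which $B=\tw$. It is a $\ttau$-geodesic,
and it returns to $\cG$ infinitely often because the faces are bounded. By
Lemma~\ref{lem:cap}(a), $\tw=\omega$ along it. This proves (c).

For (b) we use the ergodic theorem for cocycles of Boivin and Derriennic
\cite{BD}. For an ergodic additive cocycle on $\Z^2$ whose increments have more
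than two moments, it states that $B(0,x)=\E B(0,x)+o(|x|)$ almost surely.
Applying it to each ergodic component, we get $B(0,x)=\mathbf h\cdot x+o(|x|)$,
where $\mathbf h$ is a random vector with mean $h$. By (a), $\mathbf h$ lies in
the unit ball of the dual norm of $g$. Gradients of $g$ are extreme points of
this ball, and in the plane so are their limits. Hence $\mathbf h=h$ almost
surely. Convergence in $L^2$ follows from Lemma~\ref{lem:cap}(c).
\end{proof}

\end{document}
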